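\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\mathrm{Lip}}

\title{Complete Calabi-Yau metrics on Landau-Ginzburg models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a log Calabi-Yau manifold, fibered over $\C^k$ by compact Calabi-Yau varieties which degenerate at infinity. Under a condition modeled on the mirrors of Fano pairs, we construct complete Calabi-Yau metrics on $M$ and compute their volume growth. Every blow-down of the potential is a homogeneous solution of a real Monge-Amp\`ere equation. The result applies to the mirror of $\PP^n$ relative to an anticanonical divisor with any number $k<n$ of components. There the boundary is maximally degenerate, the volume growth agrees with that on the Fano side, and the blow-downs are Legendre dual to solutions of the equation of Collins-Tong-Yau.
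\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a projective manifold of dimension $n$ and let $D\in|-K_X|$ be a reduced divisor with simple normal crossings. Then $M=X\setminus D$ carries a holomorphic volume form $\Omega$ with logarithmic poles. Yau's problem \cite{YauICM} asks for a complete K\"ahler metric on $M$ whose volume form is a multiple of $\Omega\wedge\overline\Omega$.

Most of the progress has been made when $X$ is Fano and $D$ has $k$ ample components. Tian-Yau \cite{TY} solved the problem for $k=1$, and Collins-Li \cite{CL} solved it for two proportional components when $n\geq3$. For $k<n$ proportional components the model at infinity is a homogeneous solution of
\begin{equation}\label{eq:CTY}
\Big(\sum_{i=1}^k\frac{\partial v}{\partial p_i}\Big)^{n-k}\det D^2v=\text{const}\ \text{ in }\R^k_+,\qquad
\nabla v(\R^k_+)=\Big\{\sum_i x_i\geq0\Big\}.
\end{equation}
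Collins-Tong-Yau \cite{CTY} obtained such a solution from a free boundary problem, and \cite{CF,CFT} treat more general cones. Recently J.~Li and Y.~Liu \cite{LL} constructed complete Calabi-Yau metrics for arbitrary ample components with $2\leq k<n$. Their volume growth is $r^{2nk/(n+k)}$.

These are the manifolds on one side of mirror symmetry. On the other side is a \emph{hybrid Landau-Ginzburg model}, a notion due to S.~Lee (see \cite{DKY}). It is again the complement of an anticanonical divisor, but it maps properly to $\C^k$ with compact Calabi-Yau fibers, which degenerate maximally at infinity. The picture of \cite{SYZ,KS} suggests that it should carry a complete Calabi-Yau metric governed by the Legendre dual of \eqref{eq:CTY}. Metrics on such fibrations have been constructed over $\C$: by Tian-Yau \cite{TY} and Haskins-Hein-Nordstr\"om \cite{HHN} when the fiber at infinity is smooth, by Hein \cite{Hein} for rational elliptic surfaces, and by Liang \cite{Liang} for Lefschetz K3 fibrations. We know of no earlier result covering these mirrors for $k\geq2$. The usual method starts from an explicit metric near infinity. Here that would require a description of the Ricci-flat metrics on maximally degenerating fibers, and the singular fibers themselves reach infinity. In this paper we construct the metrics without such a description.

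To state the results, assume that
\[
W=(w_1,\dots,w_k):X\to(\PP^1)^k
\]
is surjective with connected fibers, and that $D=\sum_iw_i^*(\infty)$. Let $a$ be the largest number of components of $D$ through a point, and let $\mu$ be a positive multiple of $(\sqrt{-1})^{n^2}\Omega\wedge\overline\Omega$. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and
\[
x_i=\log|w_i|^2,\qquad t=\sum_i\log(1+|w_i|^2),\qquad \gamma=\frac{a+k}{k}.
\]
Fix a K\"ahler form $\omega_0$ on $X$, and let $b=\frac{n!}{(n-k)!}\int_{M_w}\omega_0^{n-k}$ for a smooth fiber $M_w$. By Lemma~\ref{lem:volume} the limit
\begin{equation}\label{eq:nu}
\nu=\lim_{T\to\infty}b^{-1}T^{-a}(x/T)_*\mu
\end{equation}
always exists as a measure on $\R^k$. Its support is a cone, which we denote by $\Gamma$. We write $\R^k_+=[0,\infty)^k$.

\begin{defn}
The pair $(X,W)$ is of \emph{Fano type} if $a>k$, the measure $\nu$ is absolutely continuous, and $\R^k_+\setminus\{0\}$ lies in the interior of $\Gamma$.
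\end{defn}

Section~\ref{sec:motivation} explains how the last condition mirrors the ampleness of the components of a divisor. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(X,W)$ be of Fano type. For every K\"ahler form $\omega_0$ on $X$ there is $\varphi\in C^\infty(M)$ such that $\omega=\omega_0+dd^c\varphi$ is a complete K\"ahler metric with $\omega^n=\mu$. Moreover, for a fixed $o\in M$ and all $r\geq1$,
\[
C^{-1}t^\gamma-C\leq\varphi\leq Ct^\gamma+C,\qquad
C^{-1}r^{\frac{2ak}{a+k}}\leq\operatorname{Vol}B(o,r)\leq Cr^{\frac{2ak}{a+k}}.
\]
\end{theorem}

No assumption is made on the singular fibers of $W$. The next theorem describes the potential at infinity. Here $\MA$ denotes the real Monge-Amp\`ere measure.

\begin{theorem}\label{thm:asymptotics}
Let $\varphi$ be the potential constructed in Theorem~\ref{thm:main}. Every sequence $T_j\to\infty$ has a subsequence along which
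\[
\sup_{\{t\leq LT_j\}}\big|T_j^{-\gamma}\varphi-\Phi(x/T_j)\big|\to0\qquad\text{for every }L.
\]
The function $\Phi:\R^k\to[0,\infty)$ is convex, nondecreasing in each variable and homogeneous of degree $\gamma$, and $\MA(\Phi)=\nu$. The gradient of its Legendre transform pushes Lebesgue measure on $\R^k_+$ forward to $\nu$.
\end{theorem}

The main example is the mirror of projective space \cite{Giv,HV}. Partition $\{0,\dots,n\}$ into $k<n$ sets $I_i$ of sizes $d_i\geq1$, and put
\begin{equation}\label{eq:mirror}
\mathbb T=\{y\in(\C^*)^{n+1}:y_0\cdots y_n=1\},\qquad w_i=\sum_{j\in I_i}y_j .
\end{equation}
This is mirror to $\PP^n$ with a union of hypersurfaces of degrees $d_1,\dots,d_k$.

\begin{corr}\label{cor:mirror}
The torus $\mathbb T$ has a smooth partial compactification $M$ on which $W$ is proper and the invariant volume form extends without zeros or poles. The manifold $M$ carries complete Calabi-Yau metrics with volume growth $r^{2nk/(n+k)}$. After a rescaling of the coordinates, the Legendre transform of every blow-down of the potential is a homogeneous solution of \eqref{eq:CTY}, in the sense of optimal transport.
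\end{corr}

\begin{remark}
We do not prove that $\Phi$ is independent of the subsequence, or that it is dual to the particular solution found in \cite{CTY}. Theorem~\ref{thm:asymptotics} concerns potentials, and we make no claim about Gromov-Hausdorff tangent cones.
\end{remark}

We obtain $\omega$ as a limit of compact metrics with nonnegative Ricci curvature. At each scale their potentials are close to convex functions of $x$, with a polynomially small error. This step follows the strategy introduced by Y.~Li \cite{Li1,Li2} for compact degenerations. A perturbed form of the monotonicity formula of Collins-Tong \cite{CT} then carries estimates from large scales to small ones. A topological argument keeps the minimum of the potential from escaping. A degree argument is also used in \cite{LL}, where it controls modes of the linearized equation. We do not linearize.

Section~\ref{sec:motivation} explains the real equation and constructs the mirror of $\PP^n$. Sections~\ref{sec:complex} and~\ref{sec:real} contain the complex and the real estimates. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:asymptotics} in Section~\ref{sec:asymptotics}.

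\section{Geometric motivation}\label{sec:motivation}

Inequalities between vectors, and between a vector and a number, are understood coordinatewise. We write $x\vee s=(\max(x_i,s))_i$, $\mathbf 1=(1,\dots,1)$ and $|x^+|=\sum_i\max(x_i,0)$. Then $t-|x^+|$ is bounded. We also write $\omega_\varphi=\omega_0+dd^c\varphi$.

Let $U\geq0$ be convex and nondecreasing on $\R^k$. Then $U(x)$ extends to a locally bounded plurisubharmonic (psh) function on $M$, and $(dd^cU)^{k+1}=0$. If $U$ grows quickly, the leading term of $\omega_U^n$ is the one containing $(dd^cU)^k$, and
\begin{equation}\label{eq:push}
x_*\Big(\tbinom nk(dd^cU)^k\wedge\omega_0^{n-k}\Big)=b\,\MA(U).
\end{equation}
At large scales the Calabi-Yau equation should therefore become $\MA(U)=\nu$, with gradient image $\R^k_+$.

For a Fano manifold with boundary components $L_1,\dots,L_k$, the two cones play the opposite roles. The volume form gives Lebesgue measure on the orthant, while a slope $x$ corresponds to the divisor class $\sum x_iL_i$; see \cite{CL,LL}. If the $L_i$ are ample, then $\R^k_+\setminus\{0\}$ lies in the interior of the cone of slopes. This is the condition we impose on $\Gamma$. When $a=n$, the condition $a>k$ is the familiar restriction $k<n$.

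Corollary~\ref{cor:mirror} follows from the two theorems and the next proposition. The construction is of a standard kind; compare \cite{Prz}.

\begin{prop}
The model \eqref{eq:mirror} has a compactification $(X,W)$ of Fano type, with $a=n$ and with $\Omega$ the invariant form. The density of $\nu$ is a multiple of $(\sum d_ix_i)_+^{n-k}$.
\end{prop}

\begin{proof}
On $\{\xi\in\R^{n+1}:\sum\xi_j=0\}$ put $\lambda_i(\xi)=\max(0,\max_{j\in I_i}\xi_j)$, and $z_j(\xi)=\lambda_i(\xi)-\xi_j$ for $j\in I_i$. The common domains of linearity of the $\lambda_i$ form a projective fan. The map $\xi\mapsto(\lambda,z)$ identifies its cones, with their lattices, with faces of
\[
\Big\{(\lambda,z)\geq0:\ \sum z_j=\sum d_i\lambda_i\Big\}.
\]
The slice $\sum\lambda_i=1$ of this cone is built from a unimodular simplex by successively adjoining the variables $0\leq z_j\leq\sum d_i\lambda_i-z_1-\dots-z_{j-1}$, for $1\leq j\leq n$. Such a polytope is called a Nakajima polytope, and it has a regular unimodular triangulation by a theorem of Dais-Haase-Ziegler; see \cite{HPPS}. We obtain a smooth projective refinement of the fan with $\sum\lambda_i=1$ on every primitive ray generator. On the corresponding toric manifold, the polar divisors $E_i$ of the $w_i$ add up to the reduced toric boundary $E$.

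Let $S_i$ be the closure of $\{w_i=a_i\}$, for general constants $a_i$. On a torus orbit contained in $E_i$, it is cut out by a nonempty sum of monomials $y_j$ with $j\in I_i$. Ratios of the $y_j$ within the blocks give independent characters, so these hypersurfaces are smooth and transverse. On the other orbits $w_i$ is regular, and Sard's theorem applies. Hence $E+\sum S_i$ has simple normal crossings.

Blow up, one at a time, the intersections of $S_i$ with the components of $E_i$, always passing to strict transforms. At each step $E$ remains anticanonical and $\operatorname{div}(w_i-a_i)=S_i-E_i$. At the end $S_i\cap E_i=\emptyset$, so $W$ is a morphism and $D=E$ has the required form.

A general fiber of $W$ in $\mathbb T$ is a general level set of $\prod y_j$ on an affine space of dimension $n+1-k\geq2$. The zero set of this polynomial is a reduced, connected union of hyperplanes. The polynomial is therefore not composite, and its general level set is irreducible.

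Outside fixed neighborhoods of the torus fixed points, $\{t\leq T\}$ has measure $O(T^{n-1})$. Near those points put $\xi_j=\log|y_j|^2$. There $|\xi|\leq C(1+t)$, and $x_i-\max_{I_i}\xi_j$ is bounded away from the hyperplanes $\xi_j=\xi_l$. Thus $\nu$ is a multiple of the image of Lebesgue measure under $\xi\mapsto(\max_{I_i}\xi_j)_i$. The preimage of $\{x'\leq x\}$ is a simplex whose volume is proportional to $(\sum d_ix_i)_+^n$. Differentiating once in each variable gives the density.
\end{proof}

\section{Plurisubharmonic functions and their growth}\label{sec:complex}

Put $\theta=dd^ct$, a smooth semipositive form on $X$ with $\theta^{k+1}=0$. The measure $e^{-t}\mu$ is a smooth positive volume form on $X$, and $dV$ denotes its multiple of mass one. Haar measure on $(\C^*)^k$ is denoted by $dH$. For a psh function $B$ on $\C^k$, let $V_B(x)$ be its maximum on the torus over $x\in\R^k$. This is a convex nondecreasing function.

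\begin{lem}\label{lem:torus}
If $T$ is large and $V_B$ is $\Lambda$-Lipschitz on $\{|x|\leq2T\}$, then
\[
\int_{\{|x|\leq T\}}(V_B-B)\,dH\leq C\Lambda T^{k-1}.
\]
\end{lem}

\begin{proof}
Fix a large dimensional constant $R_0$. For $y\in\mathbb Z^k$ let $\ell$ support $V_B$ at $y$, and put $e(y)=\max_{B_{R_0}(y)}(V_B-\ell)$. In logarithmic coordinates, $\ell+e(y)-B$ is a nonnegative superharmonic function over $B_{R_0}(y)$, equal to $e(y)$ at a point over $y$. By the mean value inequality, the integral of $V_B-B$ over the preimage of the unit cube about $y$ is at most $Ce(y)$. The spherical means of $V_B-\ell$ are convex in the radius and vanish at radius zero. Hence $e(y)\leq C\Delta V_B(B_{2R_0}(y))$. Sum over $y$ and use $\Delta V_B(B_{3T/2})\leq C\Lambda T^{k-1}$.
\end{proof}

\begin{lem}\label{lem:volume}
The limit \eqref{eq:nu} exists, is nonzero, and is homogeneous of degree $a$. If $f$ is supported in $\{x\leq L\}$, then
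\begin{equation}\label{eq:rate}
\Big|b^{-1}T^{-a}\int_Mf(x/T)\,d\mu-\int f\,d\nu\Big|\leq C_LT^{-1}\|f\|_{\Lip},
\end{equation}
where the norm includes the supremum. If $\nu=\rho\,dx$ is absolutely continuous, then:
\begin{enumerate}
\item On $\{t\leq T\}$ we can write $\mu=\mu'+\mu''$ as a sum of positive measures. The mass of $\mu''$ is at most $CT^{a-1}$, the measure $\mu'$ is supported in $\{|x|\leq C_0T\}$, and $W_*\mu'\leq CT^{a-k}dH$.
\item The density $\rho$ is log-concave.
\end{enumerate}
\end{lem}

\begin{proof}
Normal crossing coordinates show that $\mu\{t\leq T\}$ is comparable to $T^a$. Pass to a log resolution of $D$ and the divisors of the $w_i$. There $\Omega$ has at most simple poles, all lying over $D$. Use a finite partition of unity by charts in which $\Omega$ and the $w_i$ are units times monomials. Let $z_1,\dots,z_s$ define the poles in a chart, let $z'$ be the other coordinates, and put $y_j=-\log|z_j|^2$. The volume bound forces $s\leq a$. Since $y_j\leq C(1+t)$ for $j\leq s$, charts with $s<a$ contribute $O(T^{a-1})$.

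If $s=a$, the measure in the chart is a smooth function $g(z)$ times the product of Haar measure in $z_1,\dots,z_a$ and a finite measure in $z'$. All powers of $\sum_{j>a}y_j$ are integrable for the latter. We have
\[
g(z)=g(0,z')+O\Big(\sum_{j\leq a}e^{-y_j/2}\Big),\qquad x=A(y_1,\dots,y_a)+O\Big(1+\sum_{j>a}y_j\Big)
\]
for an integer matrix $A$. Integration gives \eqref{eq:rate}, where $\nu$ is a nonnegative combination of the images of Lebesgue measure on $\R^a_+$ under the matrices $A$.

If $\nu$ is absolutely continuous, each $A$ with nonzero coefficient has rank $k$. In a chart with this property the units in the $w_i$ can be absorbed into $z_1,\dots,z_a$, and we choose the charts this way from the start. For fixed $z'$, the map $W$ is then a translate of a surjective homomorphism of tori. It sends Haar measure on $\{0\leq y_j\leq CT\}$ to at most $CT^{a-k}dH$. Putting the other charts and the regions $\sum_{j>a}y_j>T$ into $\mu''$ proves (1).

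For (2), let $e^{-\psi}$ be the Lebesgue density of $W_*\mu$. By Griffiths' theorem that the Hodge line bundle is semipositive \cite{Gri}, $\psi$ is psh off the discriminant. The inequality $\theta^k\wedge\omega_0^{n-k}\leq CdV$ gives $\psi\leq t+C$. So $\psi$ extends to $\C^k$, and $V_\psi$ is uniformly Lipschitz. Put $G=T^{k-a}e^{\sum x_i-\psi}$, and define $\widetilde G$ in the same way using $V_\psi$. By (1) and Lemma~\ref{lem:torus}, for each $L$ there is a constant $A_L$ with
\[
T^{-k}\int_{\{|x|\leq LT\}}|G-\min(\widetilde G,A_L)|\,dH\to0 .
\]
Since $\min(\widetilde G,A_L)$ is a log-concave function of $x$, on each ball $\nu$ is a weak limit of log-concave measures. This proves (2).
\end{proof}

From now on $(X,W)$ is of Fano type, so that $\gamma>2$. The next two proofs compare with an auxiliary Monge-Amp\`ere equation, an idea we take from \cite{GPT,GL}.

\begin{lem}\label{lem:osc}
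Let $\lambda,T\geq1$, and let $\omega_0+\lambda\theta+dd^cu$ be a K\"ahler form on $X$ with volume form at most $e^T\lambda^kdV$. Then $\osc_Xu\leq C\lambda T$.
\end{lem}

\begin{proof}
Put $\vartheta=\theta+\omega_0/\lambda$, replace $u$ by $u/\lambda$, and normalize $\sup u=0$. Then $(\vartheta+dd^cu)^n=(\int\vartheta^n)g\,dV$ with $g\leq Ce^T$. The uniform form of Ko\l odziej's estimate \cite{EGZ,DP} bounds the oscillation of a solution of this equation in terms of $\|g\|_{L^2}$, independently of $\lambda$.

Skoda's inequality $\int e^{-\alpha u}dV\leq C$ shows that $g$ has $L^2$ norm at most $1/2$ on $\{u<-C_1T\}$. There is therefore a smooth positive probability density $g'$ with $\|g'\|_{L^2}\leq2$ and with $g'>g$ on $\{u\leq-C_1T-1\}$. By \cite{Yau} it has a smooth solution $u'$, and we may assume $-C\leq u'\leq0$. At a minimum of $u-u'$ we have $g\geq g'$, hence $u>-C_1T-1$. Thus $u\geq u'-C_1T-1$ everywhere.
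\end{proof}

\begin{corr}\label{cor:alex}
Let $\omega_\varphi$ be a K\"ahler form on $M$ with $\omega_\varphi^n\leq\mu$. Let $\ell$ be a continuous psh function, and suppose that $S=\{\varphi<\ell\}\subset\{t\leq T\}$ with $T\geq1$. Then
\[
\varphi\geq\ell-CT(1+\mu(S))^{1/k}.
\]
\end{corr}

\begin{proof}
Take $\lambda=C(1+\mu(S))^{1/k}$. There is a smooth positive volume form $F\leq e^{CT}\lambda^kdV$, of mass $\int(\omega_0+\lambda\theta)^n$, with $F>\mu$ on $\{\varphi\leq\ell-1\}$. Solve $\omega_\psi^n=F$ with $\psi-\lambda t\in C^\infty(X)$. Lemma~\ref{lem:osc} gives $\osc_S\psi\leq C\lambda T$. At a local minimum of $\varphi-\ell-\psi$ we have $dd^c(\varphi-\psi)\geq0$, and so $\mu\geq F$. Hence the minimum over $\overline S$ is attained where $\varphi>\ell-1$.
\end{proof}

We next show that every $\omega_0$-psh function is close to a function on the base, with constants that do not depend on its size.

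\begin{prop}\label{prop:fiber}
There are $\alpha,C>0$ such that, for each continuous $\omega_0$-psh function $\varphi$ on $M$, there is a psh function $B$ on $\C^k$ with
\begin{equation}\label{eq:fiber}
B(w)\leq\max_{M_w}\varphi+C(1+t),\qquad \int_Xe^{\alpha|\varphi-B|}dV\leq C.
\end{equation}
Moreover, for every $N\geq1$,
\begin{equation}\label{eq:upper}
\varphi\leq V_B\big(x\vee(-N)+\mathbf1\big)+CN\qquad\text{on }\{t\leq N\}.
\end{equation}
\end{prop}

\begin{proof}
Put $d=n-k$. Choose a very ample Hermitian line bundle with curvature at least $\omega_0$, and general sections $s_0,\dots,s_d$ with $\|s\|^2=\sum\|s_j\|^2\leq1$. Their common zero set does not dominate the base. So there is a nonzero polynomial $P$ such that, when $P(w)\neq0$, the fiber $M_w$ is smooth and $\pi_w=[s]:M_w\to\PP^d$ is finite, of some fixed degree $e$. Put $\tau=1+t+|\log|P||$.

After enlarging $P$, we may assume that for at least half of the lines $\Lambda\subset\PP^d$:
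\begin{equation}\label{eq:lines}
\begin{gathered}
\text{the curve $\pi_w^{-1}(\Lambda)$ is smooth and connected,}\\
\text{and its critical values in $\Lambda$ are at least $e^{-C\tau(w)}$ apart.}
\end{gathered}
\end{equation}
Indeed, by Bertini's theorem there is a nonempty Zariski open set $\{Q(w,\Lambda)\neq0\}$ on which the curve is smooth and connected and the critical values form an unramified covering. Their least distance is a positive continuous semialgebraic function there. By the \L ojasiewicz inequality it is at least $c|Q|^Ce^{-Ct}$. The functions $Q(w,\cdot)$ lie in a finite-dimensional space, so $|Q(w,\Lambda)|\geq c\|Q(w,\cdot)\|$ for half of the lines. It suffices to multiply $P$ by a nonzero coefficient of $Q$.

The \L ojasiewicz inequality also gives $\|s\|^2\geq c|P|^{2q}e^{-Ct}$ for some $q$. With $\zeta=(s_j/s_0)_{j\geq1}$, define
\[
B(w)=\max_{M_w\cap\{|\zeta|\leq1\}}\big(\varphi-\log\|s_0\|^2\big)+q\log|P(w)|^2 .
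\]
Since $(W,\zeta)$ is finite over $\{P\neq0\}\times\C^d$, the function $B$ is psh on $\{P\neq0\}$. It satisfies the first inequality in \eqref{eq:fiber}, and hence extends to $\C^k$.

Fix $w$ with $P(w)\neq0$. Let $u$ be $\varphi-\log\|s\|^2$ on $M_w$, minus its maximum. It is $\pi_w^*\omega_{FS}$-psh. For $1\leq j\leq e$ let $\sigma_j$ be the sum of the $j$ largest values of $u$ on a fiber of $\pi_w$, counted with multiplicity, and put $\sigma_0=0$. Then $\sigma_j$ is a continuous $j\omega_{FS}$-psh function on $\PP^d$; denote its mean by $\bar\sigma_j$. Since $\max\sigma_1=0$, we have $|\bar\sigma_1|\leq C$ and
\begin{equation}\label{eq:phiB}
|\varphi-B(w)|\leq-u+C\tau\leq-\sigma_e\circ\pi_w+C\tau .
\end{equation}

We claim that $\bar\sigma_e\geq-C\tau$. Since $\|\sigma_j-\bar\sigma_j\|_{L^1}\leq C$, some line $\Lambda$ satisfying \eqref{eq:lines} has $\int_\Lambda|\sigma_j-\bar\sigma_j|\leq C$ for all $j$. By Cartan's lemma, $|\sigma_j-\bar\sigma_j|\leq C\tau$ on $\Lambda$ outside finitely many disjoint discs, each so small that it contains at most one critical value. The preimages of these discs are disjoint discs, so their complement in $\pi_w^{-1}(\Lambda)$ is connected. The values of $u$ on this complement form an interval. It is covered by the $e$ intervals of radius $C\tau$ about the numbers $\bar\sigma_j-\bar\sigma_{j-1}$, and it meets each of them. All these numbers are therefore $O(\tau)$, which proves the claim.

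Skoda's inequality on $\PP^d$ and \eqref{eq:phiB} now give
\[
\int_{M_w}e^{\alpha|\varphi-B|}\pi_w^*\omega_{FS}^d\leq e^{C\tau(w)}.
\]
Integrating over the base yields $\int_Xe^{\alpha|\varphi-B|}J\,dV\leq C$, where $J$ is bounded below by the squared norm of a fixed nonzero section of a line bundle. A small negative power of $J$ is integrable. H\"older's inequality gives the second part of \eqref{eq:fiber}, with a smaller $\alpha$.

Finally, on a coordinate ball of radius $e^{-CN}$ about $z\in\{t\leq N\}$ we have $x\leq x(z)\vee(-N)+\mathbf1$. By Jensen's inequality, the mean of $|\varphi-B|$ on this ball is at most $CN$. The submean inequality for $\varphi$ gives \eqref{eq:upper}.
\end{proof}

\section{The Monge-Amp\`ere density and its variation}\label{sec:real}

Put $m=a-k$ and $\kappa=ak/(a+k)$. The density $\rho$ is log-concave and homogeneous of degree $m>0$. Hence $\Gamma$ is convex and $\rho^{1/m}$ is concave on it. A supporting hyperplane gives a linear function $\xi$ with $0\leq\rho^{1/m}\leq\xi$ on $\Gamma$. It is positive on $\R^k_+\setminus\{0\}$. Consequently the sets $\Gamma\cap\{x\leq L\}$ are compact, and every point of $\Gamma$ has a nonnegative coordinate.

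Let $\mathcal C$ be the class of convex nondecreasing functions $U:\R^k\to[0,\infty)$ with $U\geq c|x^+|-C$ for some $c,C>0$. The Legendre transform of $U$ is always denoted by $v$. Its domain lies in $\R^k_+$ and contains $[0,c]^k$. The measure $\MA(U)$ is the image under $\nabla v$ of Lebesgue measure on $\dom v$. If $\MA(U)$ is supported in $\Gamma$, then
\begin{equation}\label{eq:supGamma}
v(p)=\sup_{x\in\Gamma}\big(\langle x,p\rangle-U(x)\big)\quad\text{on }\dom v,\qquad\text{so}\qquad\inf U=\min_\Gamma U .
\end{equation}
Indeed, the equality holds almost everywhere, and both sides are convex and lower semicontinuous.

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
r(p)=\langle p,\nabla v(p)\rangle=U(\nabla v(p))+v(p),\qquad
\Theta_U(h)=h^{-\kappa}\int_{\dom v}\chi(r/h)\,dp .
\]
The rescaling $U_T(x)=T^{-\gamma}U(Tx)$ preserves the equation $\MA(U)=\nu$, and $\Theta_{U_T}(h)=\Theta_U(T^\gamma h)$. For exact solutions, the monotonicity of $\Theta$ is a version of the formula of Collins-Tong \cite{CT}. We give a proof by finite differences, which allows an error in a weak norm.

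\begin{prop}\label{prop:mono}
Let $U\in\mathcal C$ satisfy $U(0)\leq1$. Suppose that $\{U\leq4\}\subset\{x\leq L\}$ and that $U$ is $L$-Lipschitz on $\{U\leq4\}$. Suppose also that, for some $\sigma\in[0,1]$,
\[
\Big|\int f\,d\MA(U)-\int f\,d\nu\Big|\leq\sigma\|f\|_{\Lip}\qquad\text{whenever }\operatorname{supp}f\subset\{U\leq4\}.
\]
Then $\Theta_U'(1)\leq C_L\sigma^{1/3}$.
\end{prop}

\begin{proof}
We must bound $\Theta'_U(1)=\int|\chi'(r)|r\,dp-\kappa\int\chi(r)\,dp$. Since $v\geq-1$, the map $\nabla v$ sends $\{r\leq2\}$ into $\{U\leq3\}$. So $\{r\leq 2\}$ has measure at most $C_L$. For small $\tau>0$ put $\eps=k\tau$, $\eta=a\tau$ and
\[
f_\pm(x)=\chi\Big(\frac{U(e^{\pm\eps}x)-U(x)}{\pm\eps}\Big),\qquad
g_\pm(p)=\chi\Big(\frac{v(e^{\pm\eta}p)-v(p)}{\pm\eta}\Big),
\]
where $\chi(+\infty)=0$. By convexity $f_\pm$ is supported in $\{U\leq4\}$, and $\|f_\pm\|_{\Lip}\leq C/\tau$. In integrals over $p$ we put $x=\nabla v(p)$. Then
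\[
U(e^{\pm\eps}x)-U(x)=(e^{\pm\eps}-1)r+A_\pm,\qquad v(e^{\pm\eta}p)-v(p)=(e^{\pm\eta}-1)r+B_\pm,
\]
with $A_\pm,B_\pm\geq0$. In particular $f_+,g_+\leq\chi(r)\leq f_-,g_-$.

We have $f_+(x)=f_-(e^\eps x)$ and $g_+(p)=g_-(e^\eta p)$. The homogeneity of $\nu$ and of $dp$ therefore gives
\begin{equation}\label{eq:mono1}
\int\big[\eps(f_--f_+)+\eta(g_--g_+)\big]dp\leq(a\eps^2+k\eta^2)\int\chi(r)\,dp+C(\tau^3+\sigma).
\end{equation}
Young's inequality $U(e^{\pm\eps}x)+v(e^{\pm\eta}p)\geq e^{\pm(\eps+\eta)}r$ says that
\[
A_\pm+B_\pm\geq(e^{\pm\eps}-1)(e^{\pm\eta}-1)r .
\]
On $\{1\leq r\leq2\}$, truncate $A_\pm$ and $B_\pm$ from above at $2\eps\eta$. This can only decrease the integrand in \eqref{eq:mono1}, and we still have $A_\pm+B_\pm\geq\eps\eta r-C\tau^3$. By Taylor's formula, the integrand on this set is at least
\[
|\chi'(r)|\big(\eps^2r+\eta^2r+A_++A_-+B_++B_-\big)-C\tau^3\geq(\eps+\eta)^2|\chi'(r)|r-C\tau^3 .
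\]
Elsewhere it is nonnegative. Since $a\eps^2+k\eta^2=\kappa(\eps+\eta)^2$, we obtain $\Theta_U'(1)\leq C(\tau+\sigma\tau^{-2})$. Take $\tau$ to be a small multiple of $\sigma^{1/3}$, or let $\tau\to0$ if $\sigma=0$.
\end{proof}

A lower bound for the density controls the shape of the sublevel sets. This uses both $a>k$ and the condition on $\Gamma$.

\begin{prop}\label{prop:round}
Let $U\in\mathcal C$ satisfy $U(0)=0$ and $\MA(U)\leq\nu$, with equality on $\{U\leq2k\}$. Suppose that $v$ is finite on a neighborhood in $\R^k_+$ of the compact set $\{v\leq1\}$. If $\Theta_U(1)\geq c_0>0$, then
\[
\{|x^+|\leq C^{-1}\}\subset\{U\leq1\}\subset\{|x^+|\leq C\},
\]
where $C$ depends only on $c_0$ and $\nu$.
\end{prop}

\begin{proof}
Let $K=\Gamma\cap\{U\leq2k\}$. Since $v\geq0$, the density bound gives $\nu(K)\geq c_0$. By \eqref{eq:supGamma} and convexity along rays,
\begin{equation}\label{eq:polar}
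p\in\dom v,\quad\max_{x\in K}\langle x,p\rangle\leq\tfrac12\qquad\Longrightarrow\qquad v(p)\leq\tfrac12 .
\end{equation}
John's lemma gives a centered ellipsoid $\mathcal E$ with $z+\mathcal E\subset K\subset z+k\mathcal E$. The concavity of $\rho^{1/m}$ gives $\nu(z+\frac12\mathcal E)\geq(2k)^{-a}\nu(K)$. On $z+\frac12\mathcal E$ the subgradients of $U$ lie in $4k\mathcal E^\circ$. As linear functions they are bounded by a dimensional constant on $K$, because $0\in K$. The equation and \eqref{eq:polar} now give
\begin{equation}\label{eq:john}
\nu(K)\leq C|K|^{-1},\qquad\nu(K)\leq C|\{v\leq\tfrac12\}| .
\end{equation}
In particular $|K|\leq C$. Put $\beta=\max_K\xi$. Since $c_0\leq\nu(K)\leq\beta^m|K|$ and $m>0$, we have $\beta\geq c$.

We now find a point of $K$ well inside $\Gamma$. Let $\varpi\leq\nu$ be the image of $(1-v)_+dp$ under $\nabla v$. By \eqref{eq:john}, its mass $Z$ is at least $c\nu(K)$. On $\{v\leq1\}$ the gradient of $v$ is bounded above and lies in $\Gamma$, so it is bounded. Integration by parts gives
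\[
\int x_i\,d\varpi=\frac12\int_{\{p_i=0\}}(1-v)_+^2\geq0,\qquad
\int U\,d\varpi\leq\int r(1-v)_+\,dp=\frac k2\int(1-v)_+^2\,dp\leq\frac{kZ}2 .
\]
So the barycenter $\bar x$ of $\varpi$ lies in $\R^k_+\cap K$, and $\varpi(K)\geq Z/2$.

By the Brunn-Minkowski inequality, the density of $\xi_*(\nu|_K)$ on $[0,\beta]$ has concave $(a-1)$-th root. It is therefore at most $a\nu(K)/\beta$. For a small fixed $c'$ this gives $\varpi(K\cap\{\xi\leq c'\beta\})\leq Z/4$. Since $\xi\geq0$ on $\Gamma$, we conclude that $\xi(\bar x)\geq c'\beta/4$, and so $|\bar x|\geq c$. As $\R^k_+\setminus\{0\}\subset\operatorname{int}\Gamma$ and $U$ is nondecreasing, $K$ contains a cube $\bar x-[0,c]^k$. Together with $|K|\leq C$, this bounds the diameter of $K$.

By \eqref{eq:polar} and the assumption on $v$, the set $\{v\leq1\}$ now contains a cube $[0,c]^k$. Hence $U\geq c|x^+|-1$, which is the second inclusion. If $v(2p)\leq1$, then $r(p)\leq v(2p)-v(p)\leq1$. Thus $|\{v\leq1\}|\leq2^k\nu(K)\leq C$, and by convexity $\{v\leq1\}\subset[0,C]^k$. Taking Legendre transforms gives the first inclusion.
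\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Compact approximations}
Choose $\delta_0>0$ so that the simplex
\[
\Sigma=\Big\{c\in\R^k:\sum c_i=1,\ c_i\geq-\delta_0\Big\}
\]
lies in the interior of $\Gamma$. For $c\in\Sigma$ and large $R$, put
\[
t_{R,c}=\sum_i\log(1+e^{x_i-Rc_i}),\qquad\mu_{R,c}=e^{-t_{R,c}}\mu .
\]
This is a smooth positive volume form on $X$, with nonnegative Ricci form and $\mu_{R,c}\leq e^{CR}dV$. Define $\lambda$ by $\int(\omega_0+\lambda\theta)^n=\mu_{R,c}(X)$. By Lemma~\ref{lem:volume},
\begin{equation}\label{eq:lambda}
\lambda^k=R^a\big(\nu\{x\leq c\}+o(1)\big),
\end{equation}
so $\lambda$ is comparable to $R^{\gamma-1}$. Yau's theorem \cite{Yau} gives a unique $\varphi=\varphi_{R,c}$ such that $\varphi-\lambda t$ is smooth on $X$, the form $\omega_\varphi$ extends to a K\"ahler form on $X$, $\omega_\varphi^n=\mu_{R,c}$, and $\min_M\varphi=0$. Lemma~\ref{lem:osc} gives
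\begin{equation}\label{eq:top}
|\varphi-\lambda t|\leq C\lambda R .
\end{equation}

Let $U\in\mathcal C$ be the largest convex nondecreasing function with $U(x)\leq\varphi$. Then $\inf U=0$, and $v(p)=\sup_M(\langle p,x\rangle-\varphi)$ for $p\geq0$. In the next proposition we also allow $R=\lambda=\infty$. By this we mean that $\omega_\varphi$ is a K\"ahler form on $M$ with $\omega_\varphi^n=\mu$ and $\min\varphi=0$. Put $\delta=1/(2k\gamma)$.

\begin{prop}\label{prop:approx}
Suppose that $T\leq R$ and that
\begin{equation}\label{eq:H}
E^{-1}t\min(t,R)^{\gamma-1}-ET^\gamma\leq\varphi\leq E(t^\gamma+T^\gamma)\qquad\text{on }M .
\end{equation}
For each $L$ there is $C=C(E,L)$ such that the following hold when $T\geq C$.
\begin{enumerate}
\item $0\leq\varphi-U(x)\leq CT^{\gamma-\delta}$ on $\{x\leq LT\}$.
\item $U_T(x\vee(-C/\eps))\leq U_T(x)+C\eps$ for $x\leq L$ and $T^{-\delta}\leq\eps\leq\frac12$.
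\item If $f$ is supported in $\{x\leq L\}$, then
\[
\Big|\int f\,d\MA(U_T)-b^{-1}T^{-a}\int_Mf(x/T)\,\omega_\varphi^n\Big|\leq CT^{-\delta/2}\|f\|_{\Lip}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Take $B$ from Proposition~\ref{prop:fiber} and write $V=V_B$. From \eqref{eq:fiber}, \eqref{eq:upper} and $\varphi\geq0$ we get
\begin{equation}\label{eq:Vbounds}
-C(1+|x|)\leq V(x)\leq C(|x^+|^\gamma+T^\gamma).
\end{equation}
By \eqref{eq:top}, the slopes of $V$ lie in $[0,\lambda+C]^k$. Put $T'=C_1T/\eps$ and $N=C_0T'$. Here $C_0\geq1$ is as in Lemma~\ref{lem:volume}, and $C_1$ is large in terms of $E$ and $L$. We may assume $N\leq T^\gamma$.

Let $\ell$ be an affine function supporting $V$ at a point of $[-N,LT]^k$. By \eqref{eq:Vbounds} we have $\ell(0)\leq CT^\gamma$, and the slope of $\ell$ is at most $CT^{\gamma-1}$, with $C$ independent of $C_1$. Consider the psh function
\[
\hat\ell=(1-\eps)\,\ell(x\vee(-N))-2T'^{\gamma-1},\qquad\text{and put}\qquad S=\{\varphi<\hat\ell\}.
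\]
Then $S\subset\{t\leq T'\}$. If $R/T$ exceeds a large constant, this follows from the lower bound in \eqref{eq:H}. Otherwise it follows from \eqref{eq:top}, because $\hat\ell\leq CT^\gamma+(1-\eps/2)\lambda t$.

On $S\cap\{|x|\leq N\}$ we have $\ell>0$, and hence $\varphi<V-2T'^{\gamma-1}$. So either $V-B>T'^{\gamma-1}$ or $B-\varphi>T'^{\gamma-1}$. By Lemma~\ref{lem:torus} and \eqref{eq:Vbounds}, the first alternative holds over a set of Haar measure at most $CT'^{k-1}$. By \eqref{eq:fiber}, the second holds on a set of $\mu$-measure at most $C\exp(T'-\alpha T'^{\gamma-1})\leq C$. Lemma~\ref{lem:volume}(1) now gives $\mu(S)\leq CT'^{a-1}$. By Corollary~\ref{cor:alex},
\[
\varphi\geq\hat\ell-CT'^{\gamma-1/k}\geq\hat\ell-CT^{\gamma-\delta}.
\]
The right side is a convex nondecreasing function of $x$, so it is at most $U$. Varying $\ell$ and using \eqref{eq:upper}, we find that on $\{x\leq LT\}$
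\[
V(x\vee(-N))-C\eps T^\gamma\leq U(x)\leq\varphi\leq V(x\vee(-N))+CT^{\gamma-\delta}.
\]
This proves (2), and the choice $\eps=T^{-\delta}$ proves (1).

For (3), assume first that $f$ is smooth and independent of $x_i$ when $x_i\leq-L$, for each $i$. Then $f(x/T)$ is smooth with compact support in $M$, and
\[
\pm dd^cf(x/T)\leq C\|f\|_{C^2}\,dd^cq,\qquad q=\sum_ig(x_i/T),
\]
for a fixed smooth convex function $g$ which is constant near $-\infty$. Choose $T_1=CT$ so that the support lies in $\{t<T_1\}$. On $\{t\leq2T_1\}$, the functions $\varphi$ and $U(x)$ are bounded by $CT^\gamma$, and $q$ is bounded by $C$.

Take the maximum of each of these functions with a suitable affine function of $t$. This leaves it unchanged on $\{t\leq T_1\}$ and extends it by that affine function on $\{t\geq2T_1\}$. Thus $\omega_\varphi$ and $\omega_U$ extend from $\{t<T_1\}$ to positive currents on $X$ with bounded potentials, in the class of $\omega_0+CT^{\gamma-1}\theta$. Likewise $dd^cq$ extends in the class of $CT^{-1}\theta$. Since $\theta^{k+1}=0$ and $k(\gamma-1)=a$, we obtain
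\[
\int_{\{t<T_1\}}dd^cq\wedge\omega_\varphi^j\wedge\omega_U^{n-1-j}\leq CT^{a-\gamma},\qquad
\int_{\{t<T_1\}}(dd^cU)^j\wedge\omega_0^{n-j}\leq CT^{j(\gamma-1)} .
\]
Integration by parts and (1) give
\[
\Big|\int f(x/T)(\omega_\varphi^n-\omega_U^n)\Big|\leq CT^{a-\delta}\|f\|_{C^2}.
\]
In the expansion of $\omega_U^n$, the terms with $j<k$ have mass $O(T^{a-1})$. By \eqref{eq:push}, the difference in (3) is therefore at most $CT^{-\delta}\|f\|_{C^2}$.

This holds for every $L$. Together with Lemma~\ref{lem:volume}(1), it shows that both measures have mass $O(T^{-\delta})$ on $\{x\leq L\}$ outside a fixed cube. A general Lipschitz function can thus be cut off and then mollified at scale $T^{-\delta/2}$, which proves (3).
\end{proof}

Suppose that \eqref{eq:H} holds with a fixed $E$ along a sequence with $T\to\infty$. By (2), a subsequence of the $U_T$ converges uniformly on each set $\{x\leq L\}$ to some $U_\infty\in\mathcal C$ with $\inf U_\infty=0$. We call $U_\infty$ a \emph{limit at scale $T$}. By (1) it is also the uniform limit of the rescaled potentials, and (3) determines its Monge-Amp\`ere measure.

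\subsection{Choice of the parameter}
By \eqref{eq:top}, condition \eqref{eq:H} always holds at $T=R$, with a uniform $E$.

\begin{lem}\label{lem:top}
Let $\Psi$ be a limit at scale $R$ along a sequence whose parameters converge to $c$, and let $v$ be its Legendre transform. Then $\MA(\Psi)=\nu|_{\{x\leq c\}}$ and $\{\Psi=0\}\subset\{x\leq c\}$. If $\Psi(0)=0$, then all $c_i$ are positive, $\nabla v(0)=0$, and $v>0$ away from the origin.
\end{lem}

\begin{proof}
The equation follows from Proposition~\ref{prop:approx}(3). By \eqref{eq:lambda} and \eqref{eq:top}, the slopes of $\Psi$ lie in a cube $[0,\lambda_\infty]^k$ of volume $\nu\{x\leq c\}$. So $\nabla v$ is the optimal transport map from this cube to $\nu|_{\{x\leq c\}}$. Since $v(0)=0$, we have $v(p)\leq\langle c,p\rangle$ on the cube, which gives the inclusion.

Jhaveri-Savin \cite[Theorem 1.1]{JS} prove that the optimal map between doubling measures on bounded convex domains is H\"older continuous up to the boundary. Our measures are doubling because $\rho^{1/m}$ is concave. Applying the theorem in both directions shows that $\nabla v$ is a homeomorphism of the closed cube onto $\Gamma\cap\{x\leq c\}$.

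Suppose $\Psi(0)=0$, so that $v\geq0$. Let $v(p)=0$, and put $y=\nabla v(sp)$ for some $0\leq s<1$. Since $sp$ minimizes $v$, we have $y\geq0$ and $\langle y,sp\rangle=0$. Hence $\Psi$ vanishes on $\{x\leq y\}$. If $y\neq0$, then $y\in\operatorname{int}\Gamma$, and $\Psi$ would vanish on an open set of positive Monge-Amp\`ere measure. Thus $y=0$ for all $s$, and injectivity gives $p=0$. Finally, $0<v(\lambda_\infty e_i)\leq\lambda_\infty c_i$.
\end{proof}

\begin{lem}\label{lem:KKM}
For every large $R$ there is $c\in\Sigma$ such that $U(0)\leq\min_\Gamma U+1$.
\end{lem}

\begin{proof}
Both $\lambda$ and $\varphi-\lambda t\in C^\infty(X)$ depend continuously on $c$, so $U$ does too, locally uniformly. Let $y(c)$ be the unique minimizer of $U+R^{-3}|x|^2$ on $\Gamma$. It is continuous in $c$. By \eqref{eq:top}, the minimum of $U$ on $\Gamma$ is attained in $\{|x|\leq CR\}$. Hence $U(y(c))\leq\min_\Gamma U+1$ and $|y(c)|\leq CR$.

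By \eqref{eq:supGamma}, any limit of $y(c)/R$ lies in the zero set of the corresponding $\Psi$. Lemma~\ref{lem:top} therefore shows that, for large $R$, we have $y_i(c)<0$ on the face $c_i=-\delta_0$. The closed sets
\[
\Sigma_i=\{c\in\Sigma:y_i(c)=\max_jy_j(c)\}
\]
cover $\Sigma$. Since $\max_jy_j\geq0$, the set $\Sigma_i$ misses the face $c_i=-\delta_0$. By the Knaster-Kuratowski-Mazurkiewicz lemma the $\Sigma_i$ have a common point. There $y(c)=s\mathbf1$ with $s\geq0$, so $U(0)\leq U(y(c))$.
\end{proof}

\subsection{The growth estimate}
Take $R_j\to\infty$, choose the parameters by Lemma~\ref{lem:KKM}, and denote the potentials by $\varphi_j$ and their convex minorants by $U_j$. By \eqref{eq:supGamma}, every limit of this sequence, at any scale, vanishes at the origin. Pass to a subsequence which has a limit $\Psi$ at scale $R_j$. By Lemma~\ref{lem:top}, the coordinates of the parameters are eventually bounded below by a positive constant.

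\begin{prop}\label{prop:growth}
There are $E$ and $T_0$ such that, for all large $j$,
\begin{equation}\label{eq:growth}
E^{-1}t\min(t,R_j)^{\gamma-1}\leq\varphi_j\leq Et^\gamma
\end{equation}
on $\{t\geq T_0\}$. The $\varphi_j$ are uniformly bounded on $\{t\leq T_0\}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:top}, the small sublevel sets of $\Psi$ lie in the region where $\MA(\Psi)=\nu$, and those of its Legendre transform shrink to the origin. Proposition~\ref{prop:mono}, with $\sigma=0$, shows that $\Theta_\Psi(h)\geq c_0>0$ for all small $h$. Proposition~\ref{prop:round} at all small scales then shows that $\Psi$ is comparable to $|x^+|^\gamma$ when $|x^+|$ is small.

Combining this with convexity and \eqref{eq:top}, we find $E$ with the following property: for each $\eps>0$, the estimate \eqref{eq:growth} holds on $\{t\geq\eps R_j\}$ once $j$ is large. We also take $E>2C^\gamma$, where $C$ is the constant of Proposition~\ref{prop:round} for this $c_0$.

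Let $T_j\geq1$ be the least number such that \eqref{eq:growth} holds on $\{t\geq T_j\}$. Then $T_j/R_j\to0$. From \eqref{eq:fiber}, \eqref{eq:upper} and the monotonicity of $V_B$, we get $\varphi_j\leq C'T_j^\gamma$ on $\{t\leq T_j\}$. So \eqref{eq:H} holds, with a uniform constant, at every scale $T_j\leq T\leq R_j$. It remains to bound $T_j$.

Suppose that $T_j\to\infty$ along a subsequence, and let $U_\infty$ be a limit at scale $T_j$. Then $\MA(U_\infty)=\nu$ and $U_\infty(0)=0$. By \eqref{eq:H}, its Legendre transform is finite on all of $\R^k_+$. In particular $U_j(0)=o(T_j^\gamma)$.

Fix a small $\eps>0$. For $T_j\leq T\leq\eps R_j$, Proposition~\ref{prop:mono} applies to $(U_j)_T$ with a uniform $L$ and with $\sigma\leq C'T^{-\delta/2}$. This follows from Proposition~\ref{prop:approx}(3) and \eqref{eq:rate}, because $t_{R_j,c}$ is exponentially small in $R_j$ on $\{x\leq LT\}$. Integrating the resulting inequality gives, for $h\geq1$,
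\[
\Theta_{U_j}(hT_j^\gamma)\geq\Theta_{U_j}(\eps^\gamma R_j^\gamma)-C'T_j^{-\delta/6}.
\]
The density is continuous under our limits. Indeed, gradients of convex functions converge almost everywhere, and the sets $\{r\leq2h\}\subset\{v\leq2h\}$ are uniformly bounded. Hence
\[
\Theta_{U_\infty}(h)\geq\Theta_\Psi(\eps^\gamma)\geq c_0
\]
for $h\geq1$, and by monotonicity for all $h>0$. Proposition~\ref{prop:round}, at every scale, gives
\[
C^{-\gamma}|x^+|^\gamma\leq U_\infty\leq C^\gamma|x^+|^\gamma .
\]
By uniform convergence, \eqref{eq:growth} then holds on $\{t\geq T_j/2\}$ for large $j$. This contradicts the choice of $T_j$.
\end{proof}

\subsection{The complete metric}
Write $\omega_j=\omega_{\varphi_j}$, and let $\Delta$ be the trace of $dd^c$ for the metric under discussion. Since $\operatorname{Ric}\omega_j\geq0$, the Chern-Lu inequality gives
\[
\Delta\big(\log\tr_{\omega_j}\omega_0-A\varphi_j\big)\geq\tr_{\omega_j}\omega_0-C
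\]
for a uniform $A$. The function in parentheses tends to $-\infty$ along $D$, and $\varphi_j\geq0$. The maximum principle gives $\tr_{\omega_j}\omega_0\leq Ce^{A\varphi_j}$. With the equation, this makes $\omega_j$ locally uniformly equivalent to $\omega_0$. By the Evans-Krylov and Schauder estimates, a subsequence of the $\varphi_j$ converges in $C^\infty_{loc}(M)$. The limit $\varphi$ has minimum zero and the stated growth, and $\omega=\omega_\varphi$ satisfies $\omega^n=\mu$.

To prove completeness we approximate $\omega$ by complete metrics. By Cheng-Yau \cite{CY} and Kobayashi \cite{Kob}, the equation
\[
(\omega_j+dd^cu_j)^n=e^{u_j}\mu
\]
has a smooth solution on $M$ for which $\omega_j'=\omega_j+dd^cu_j$ is complete and of Poincar\'e type. It satisfies $u_j=-\sum\log(\log\|s_l\|^2)^2+O(1)$, where the $s_l$ define the components of $D$. The equation gives $\operatorname{Ric}\omega_j'\geq-2\pi\omega_j'$.

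The maximum principle gives $u_j\leq0$. For $0<\eta<1$, the function $u_j+\eta\varphi_j$ attains a minimum, and there $\omega_j'\geq(1-\eta)\omega_j$. Therefore
\[
u_j+\eta\varphi_j\geq n\log(1-\eta)-\sup_M(t_{R_j,c}-\eta\varphi_j)\geq n\log(1-\eta)-o(1).
\]
For the last step, note that $t_{R_j,c}$ is exponentially small where $t\leq\eps R_j$, for a small fixed $\eps$. Elsewhere $t_{R_j,c}\leq t\leq\eta\varphi_j$ by \eqref{eq:growth}. Thus $u_j\to0$ locally uniformly, and $\psi_j=\varphi_j+u_j$ satisfies $\psi_j\geq C^{-1}t-C$. The Chern-Lu argument applies to $\psi_j$ as well, so $\omega_j'\to\omega$ in $C^\infty_{loc}$.

For $\omega'_j$ we have $\Delta\psi_j\leq n$ and $\Delta t\geq0$. Under a lower Ricci bound, the weak Harnack inequality for supersolutions and the $L^q$ mean value inequality for subsolutions hold with uniform constants \cite{SC}. The first bounds an $L^q$ mean of $\psi_j+C$, and hence of $t$, on $B_{\omega_j'}(o,2r)$. The second then gives $t\leq C(r)$ on $B_{\omega_j'}(o,r)$, independently of $j$. Any curve from $o$ of $\omega$-length less than $r$ therefore stays in the compact set $\{t\leq C(r)\}$. So $\omega$ is complete.

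Now apply the same two inequalities to the Ricci-flat metric $\omega$, where they are scale invariant. Since $\Delta\varphi\leq n$ and $t^\gamma\leq C(\varphi+1)$, they give
\[
B(o,r)\subset\{t\leq T\},\qquad T=Cr^{2/\gamma},\quad r\geq1 .
\]
Thus $\mu(B(o,r))\leq CT^a$. This is the upper volume bound, since $2a/\gamma=2ak/(a+k)$.

For the lower bound put $\lambda=T^{\gamma-1}$ and $A=c\lambda^k/\mu(B(o,r))$, with $c$ small. As in Corollary~\ref{cor:alex}, there is $\psi$ with $\omega_\psi^n\geq A\mu$ and $\osc\psi\leq CT^\gamma$ on $B(o,r)$. The arithmetic-geometric mean inequality gives $\Delta(\psi-\varphi)\geq n(A^{1/n}-1)$ on this ball. By Laplacian comparison,
\[
(A^{1/n}-1)r^2\leq C\osc_{B(o,r)}(\psi-\varphi)\leq CT^\gamma\leq Cr^2 .
\]
Hence $A\leq C$, and $\mu(B(o,r))\geq c\lambda^k=cT^a$. This proves Theorem~\ref{thm:main}.\qed

\section{Asymptotics}\label{sec:asymptotics}

The errors in Proposition~\ref{prop:mono} are summable over scales, so the density has a limit at infinity. As in \cite{CT}, the case of equality then forces homogeneity.

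\begin{proof}[Proof of Theorem~\ref{thm:asymptotics}]
The potential $\varphi$ satisfies \eqref{eq:H} with $R=\infty$, with one constant $E$ for all $T\geq1$. So there is a limit $\Phi$ along a subsequence of the scales $T_j$. It satisfies $\MA(\Phi)=\nu$ and is comparable to $|x^+|^\gamma$. In particular its Legendre transform $v$ has domain $\R^k_+$. Only homogeneity remains to be proved.

Propositions~\ref{prop:approx} and~\ref{prop:mono} give $h\Theta_U'(h)\leq Ch^{-\delta/(6\gamma)}$ for large $h$. Since $\Theta_U\geq0$, it has a finite limit at infinity. Hence $\Theta_\Phi$ is constant. With $\chi_h=\chi(\cdot/h)$ and $r=\langle x,\nabla\Phi\rangle$, this means that
\begin{equation}\label{eq:equality}
\int|\chi_h'(r)|r\,d\nu=\kappa\int\chi_h(r)\,d\nu\qquad\text{for all }h>0 .
\end{equation}
At $\nu$-almost every $x$, the function $\Phi$ has an invertible Alexandrov Hessian, and its inverse is the Hessian of $v$ at $p=\nabla\Phi(x)$; see \cite{McC}. Put $A=\langle D^2\Phi\,x,x\rangle$ and $B=\langle D^2v\,p,p\rangle$. The Cauchy-Schwarz inequality gives $AB\geq r^2$.

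Along a ray $s\mapsto e^sx$, the function $r$ is nondecreasing, with derivative $r+A$ almost everywhere. Integrating by parts along rays in $x$, and likewise along rays in $p$, gives
\[
a\int\chi_h\,d\nu\geq\int|\chi_h'|(r+A)\,d\nu,\qquad k\int\chi_h\,d\nu\geq\int|\chi_h'|(r+B)\,d\nu .
\]
Equality in the first requires $\chi_h(r)$ to be absolutely continuous on almost every ray. Add the two inequalities with weights $k/a$ and $a/k$, and use $\frac kaA+\frac akB\geq2r$. The result is $\int|\chi_h'|r\,d\nu\leq\kappa\int\chi_h\,d\nu$.

By \eqref{eq:equality}, equality holds at each step, for every $h$. Note that $r\geq\Phi>0$ on $\Gamma\setminus\{0\}$. So on almost every ray in $\Gamma$, the function $r$ is locally absolutely continuous and $A=(a/k)r$. Therefore $r(e^sx)=e^{\gamma s}r(x)$. Since $\Phi(0)=0$, the function $\Phi$ is homogeneous of degree $\gamma$ on $\Gamma$. By \eqref{eq:supGamma}, $v$ is homogeneous, and hence so is $\Phi$ on all of $\R^k$.
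\end{proof}

\end{document}
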